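\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\epsilon}
\newcommand{\ti}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cm}{\mathcal M}
\newcommand{\ce}{\mathcal E}
\newcommand{\cs}{\mathcal S}
\newcommand{\cu}{\mathcal U}
\newcommand{\eout}{e_{\mathrm{out}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Non-smoothable homology $4$--spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct closed topological $4$--manifolds which have the integral homology of $S^4$ and admit no smooth structure. The obstruction comes from instantons on large pieces of the universal cover, whose intersection pairing vanishes identically.
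\end{abstract}

\section{Introduction}

By Freedman's classification \cite{FQ} every unimodular form is the intersection form of a closed, simply connected topological $4$--manifold. Donaldson \cite{D1} showed that this manifold cannot be smoothed if the form is definite and not diagonal. When the fundamental group is non-trivial there are more forms to examine. Friedl, Hambleton, Melvin and Teichner \cite{FHMT} applied Donaldson's theorem to finite coverings, and Bohr \cite{Bohr} did the same with Furuta's inequality \cite{Fu2}. Fr\o yshov \cite{Fr} proved a diagonalization theorem for forms with coefficients in a bundle of infinite cyclic groups. For closed manifolds its extra hypotheses were removed by Nakamura \cite{Nak}, who also found a twisted version of Furuta's inequality.

These results rule out smooth structures on many manifolds with vanishing Kirby--Siebenmann invariant, but none of them gives a restriction when the signature is zero. This raises the question of how much homology a closed $4$--manifold needs in order to be non-smoothable. We show that it needs none.

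\begin{thm}\label{thm:main}
There is a closed topological $4$--manifold $N$ with
\[H_*(N;\z)\cong H_*(S^4;\z)\]
which admits no smooth structure. In fact there are infinitely many such manifolds, with pairwise non-isomorphic fundamental groups, for which the intersection pairing on $H_2(\ti N;\z)$ is identically zero.
\end{thm}

Here $\ti N$ is the universal cover. To our knowledge, no non-smoothable homology $4$--sphere has appeared in the literature.

\begin{cor}
There is a homology $4$--sphere which is not homeomorphic to any simplicial complex.
\end{cor}

\begin{proof}
In a triangulated $4$--manifold the vertex links are homotopy $3$--spheres. By Perelman's theorem the triangulation is a PL structure, and PL $4$--manifolds are smoothable.
\end{proof}

{\bf Remarks.} {\bf(i)} By construction $N\#k(S^2\times S^2)$ is smoothable for some $k$, so the Kirby--Siebenmann invariant of $N$ vanishes. Every finite covering of $N$ has signature zero.

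{\bf(ii)} In the first example $\pi_1(N)$ has generators $a$ and $x_i$, $i\in\z/100$, and relations
\[a^3=1,\qquad x_0ax_0^{-1}=a^{-1},\qquad x_i[x_{i+5},x_{i+6}][x_{i+17},x_{i+20}]=1.\]
The element of order $3$ is essential to the proof. We do not know whether there are examples with torsion-free or with finite fundamental group.

\medskip

We now describe the argument. The group $\Ga=\pi_1(N)$ acts properly and cocompactly on a contractible $2$--complex $K$, and the subgroup $G=\la a\ra$ fixes a line in $K$. If $N$ were smooth, one would expect the instantons of charge one on $\ti N$ to form a $5$--manifold with boundary $\ti N$. For homological reasons $G$ could not act freely on such a manifold. But $N$ is built so that the $G$--invariant instantons have expected dimension $-3$.

The difficulty is to make sense of this moduli space. Taubes' theory of periodic ends \cite{T2} concerns infinite cyclic coverings, and a homology sphere has none. On other infinite coverings the linearized operators are in general not Fredholm; compare Kato's work on the monopole map \cite{Kato}. We instead embed a large piece of $\ti N$ in a closed manifold $Z$. This manifold has very large $b^+$, but its positive classes lie far from the centre of the piece, and we relax the instanton equation along them. The main new point is an energy quantization, uniform in the size of the piece, which holds because $K$ is $2$--dimensional. It shows that a solution with some energy near the centre has almost all of its energy in a set of bounded diameter.

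Several other ingredients are borrowed. Fixed points in the charge one moduli space were used to study group actions by Furuta \cite{Fu1}, Braam--Mati\'c \cite{BM} and Hambleton--Lee \cite{HL}, and our index calculation is of the kind made by Fintushel--Stern \cite{FS}. Solving the instanton equation modulo a finite-dimensional space goes back to Taubes \cite{T1} and Donaldson \cite{D2}. Freedman's theory has been applied to homology lens spaces by Weinberger \cite{W} and Kwasik--Lawson \cite{KL}, among others. Acyclic square complexes of non-positive curvature appear in Leary's paper \cite{Leary}.

The examples are constructed in Section~\ref{sec:examples} and the closed manifolds $Z$ in Section~\ref{sec:closing}. Section~\ref{sec:equation} introduces the modified equation, whose Abelian solutions are found in Section~\ref{sec:abelian}. Section~\ref{sec:quant} proves the quantization, and Section~\ref{sec:invariant} computes the index at invariant solutions. The theorem is proved in Section~\ref{sec:proof}.

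\section{The examples}\label{sec:examples}

Throughout, $G=\z/3$.

\medskip
{\bf(I)} Let $Y$ be the result of $+3$ surgery on the right-handed $(2,5)$ torus knot, and let $\Si\to Y$ be the covering with group $H_1(Y)=G$. A strong inversion of the knot extends to an orientation preserving diffeomorphism $\phi$ of $Y$ which acts as $-1$ on $H_1(Y)$. After an isotopy, $\phi$ is the identity on a $3$--ball $\Delta\subset Y$.

\begin{lemma}\label{lemma:Q}
$\Si$ is an integral homology sphere. It bounds a compact, simply connected, smooth $G$--manifold $Q$ whose fixed set is a closed surface $\Phi$ of genus $2$ with $\Phi\cdot\Phi=1$. The intersection form of $Q$ is a $G$--invariant sum $\la1\ra\oplus(-E_8)$, and a generator of $G$ has traces $1$ and $-4$ on the two summands.
\end{lemma}

\begin{proof}
In the trace of the surgery, the core of the $2$--handle and a pushed-in fibre surface of the knot form a closed surface of genus $2$ and square $3$. Let $Q$ be the $3$--fold cyclic covering branched along it. Then $\Phi\cdot\Phi=1$. The part of $Q$ over the $4$--ball is the Milnor fibre of $z_1^2+z_2^3+z_3^5$, which is simply connected and has form $-E_8$. Its quotient is a ball, so $G$ has no non-zero invariant vector in $-E_8$ and the trace there is $-4$. The rest of $Q$ is a single $2$--handle, which contributes the summand generated by $[\Phi]$. The form is unimodular, so $\Si$ is a homology sphere.
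\end{proof}

{\bf(II)} Let $B_1$ be the $2$--complex of the presentation
\[\la\, x_i\mid x_i[x_{i+5},x_{i+6}][x_{i+17},x_{i+20}]\,\ra,\qquad i\in\z/100,\]
where $[x,y]=xyx^{-1}y^{-1}$. Divide each $9$--gon into nine unit squares by joining its centre to the midpoints of its sides.

\begin{lemma}
$B_1$ is acyclic and locally CAT(0), and the embedded loop $\lambda$ formed by the edge $x_0$ is a local geodesic.
\end{lemma}

\begin{proof}
The matrix of exponent sums is the identity, so $B_1$ is acyclic. For the curvature condition we must check that all vertex links have girth at least $4$, see \cite[II.5]{BH}. This is clear at the new vertices.

The link of the original vertex has vertices $i^+$ and $i^-$, the initial and terminal ends of $x_i$. There is one edge from $i^-$ to $(i+d)^+$ for each $d\in\{5,\pm1,\pm3\}$, one from $i^-$ to $(i+d)^-$ for $d=1,3$, and one from $i^+$ to $(i+d)^+$ for $d=11,20$. There are no loops or double edges. No three numbers from $\{\pm1,\pm3\}$, or from $\{\pm11,\pm20\}$, have sum $0$ modulo $100$. The difference of two elements of $\{5,\pm1,\pm3\}$ is even and at most $8$ in absolute value, so it belongs to neither of these sets. Hence there are no triangles.

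Finally, $0^+$ and $0^-$ are not adjacent, so $\lambda$ is locally geodesic.
\end{proof}

Let $B$ be the one-point union of $n\ge1$ copies of $B_1$, with $\lambda$ in the first copy, and let $\Lambda=\pi_1(B)$. Set
\[\Ga:=\Lambda*_{\la x_0\ra}\bigl(G\rtimes\la x_0\ra\bigr),\]
where $x_0$ acts on $G$ by inversion. This group is perfect. By Grushko's theorem different values of $n$ give non-isomorphic groups.

Let $\ell\subset\ti B$ be the lift of $\lambda$ preserved by $x_0$. Let $K$ be the quotient of $\Ga\times_\Lambda\ti B$ by the relations $(\gamma g,y)\sim(\gamma,y)$ for $g\in G$, $y\in\ell$. Thus $K$ is a tree of copies of $\ti B$, glued three at a time along geodesics, and so it is a CAT(0) square complex \cite[II.11]{BH}. The group $\Ga$ acts properly on $K$ with quotient $B$. The distinct translates of $\ell$ are disjoint, and we call them the {\em axes}. The action is free off the axes, and the fixed set of $G$ is $\ell$.

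\medskip
{\bf(III)} Thicken the square complex $B$ to an oriented $5$--dimensional handlebody, with one handle for each cell, attached only to the handles of the faces of that cell. The handles belonging to $\lambda$ form a copy of $S^1\times D^4$, each of them being an arc times $D^4$. By general position we may assume that the other handles meet $S^1\times D^4$ only in the product of $S^1$ with a $3$--ball in $S^3$. Identify this ball with $\Delta$, and replace $S^1\times D^4$ by the mapping torus of
\[\mathrm{cone}(\phi):\mathrm{cone}(Y)\to\mathrm{cone}(Y).\]
Call the resulting space $T$. Its boundary $M_0$ is a closed, oriented, smooth $4$--manifold with
\[\pi_1(M_0)=\Lambda*_{\la x_0\ra}\bigl(\pi_1(Y)\rtimes_\phi\la x_0\ra\bigr),\qquad\chi(M_0)=2\chi(B)=2.\]

Let $Y^\circ$ be the complement in $Y$ of an open ball containing $\Delta$. The handle of one vertex of $\lambda$ contains in its boundary a slab $Y^\circ\times[0,1]\subset M_0$ which is disjoint from all other handles. Choose $k$ disjoint circles in the slab which normally generate $\pi_1(\Si)$ in $\pi_1(Y)$. Do surgery on them, with framings for which the spin structure of the slab extends. This turns the slab into a spin manifold $W$ with $\pi_1(W)=G$, and it turns $M_0$ into a smooth manifold $M$ with $\pi_1(M)=\Ga$.

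The circles lift to null-homologous circles in the triple covering of the slab. Hence the $k$ belt spheres have algebraic duals over $\z[G]$ in $H_2(\ti W)=\pi_2(W)$. Since $W$ is spin and $G$ has odd order, we can add multiples of belt spheres to the duals so that their intersections and self-intersections vanish. Thus $\pi_2(W)$ contains a hyperbolic form of rank $2k$.

By Freedman's embedding theorem, a hyperbolic form in $\pi_2$ of a $4$--manifold with finite fundamental group is realized by topological connected summands $S^2\times S^2$; see \cite[Section~10.3]{FQ} and \cite{PRT}. Applying this inside $W$ we obtain a homeomorphism
\begin{equation}\label{eqn:MN}
M\approx N\#k(S^2\times S^2),
\end{equation}
which defines the topological manifold $N$. It has $\pi_1(N)=\Ga$ and $\chi(N)=2$. Since $\Ga$ is perfect, $N$ is a homology $4$--sphere.

\section{Closing up the universal cover}\label{sec:closing}

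Let $I$ be the set of lifts to $\ti M$ of the $k$ summands in \eqref{eqn:MN}. Then $\Ga$ acts freely on $I$. Each $i\in I$ determines a hyperbolic plane $P_i\subset H_2(\ti M)$, which is carried by a component $W_i$ of the preimage of $W$. A copy of $Q$ or $-Q$ will be called a {\em cap}.

\begin{lemma}\label{lemma:Z1}
Any compact subset of $\ti M$ lies in a $G$--invariant open set which embeds equivariantly in a closed, simply connected, smooth $G$--manifold $Z_1$ with the following properties.
\begin{description}
\item[(i)] Outside the closure of the open set there is a finite family of disjoint caps, permuted by $G$. Exactly two of them are invariant. These are $Q$ and $-Q$ with the given action, and they contain the fixed set.
\item[(ii)] $H_2(Z_1)$ is the orthogonal sum of the second homology groups of the caps and of those $P_i$ for which $W_i$ lies in the open set.
\end{description}
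The open set may be taken to contain a fixed collar of each of these $W_i$.
\end{lemma}

\begin{proof}
The $\Ga$--covering of $M_0$ bounds a branched covering $\ti T$ of $T$. This has one handle for each cell of $K$, and the handles along an axis form a copy of $\mathrm{cone}(\Si)\times\R$.

Let $K_0\subset K$ be a large finite, convex, $G$--invariant subcomplex meeting $\ell$, and let $T_0\subset\ti T$ be the union of its handles. Then $T_0$ is a contractible homology manifold, so $\partial T_0$ has the homology of $S^4$. An axis which meets $K_0$ does so in a segment or a point, and it contributes two cones on $\Si$, of opposite orientations, to $\partial T_0$. Replace these cones equivariantly by caps. The result is a smooth manifold $Z_0$ whose second homology is the sum of that of the caps.

The manifold $Z_0$ is obtained from a disjoint union of $4$--spheres and doubles of $Q$ by surgeries on $0$--spheres and circles, one for each edge and square of $K_0$ not contained in an axis. Hence $\pi_1(Z_0)=\pi_1(K_0)=1$.

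Now perform the surgeries defining $W$ in every lift of the slab contained in $\partial T_0$, and call the result $Z_1$. Each surgery preserves simple connectivity and raises $b_2$ by $2$. The summands listed in (ii) are unimodular and mutually orthogonal, and their ranks add up to $b_2(Z_1)$. For the open set take a small invariant neighbourhood of the given compact set and of the $W_i$ just created.
\end{proof}

Two closed surfaces in $\ti N$ may be regarded as surfaces in $\ti M$ which avoid the lifted summands. By (ii) they are null-homologous in a suitable $Z_1$. Hence the intersection pairing on $H_2(\ti N)$ vanishes.

It remains to prove that $N$ is not smoothable. {\em From now on we assume that $X$ is a smooth manifold homeomorphic to $N$.}

\begin{lemma}\label{lemma:stable}
After increasing $k$ by surgeries on trivial circles in the slab, there is a $\Ga$--equivariant family of disjoint, smoothly embedded copies $V_i\subset\ti M$, $i\in I$, of the punctured $S^2\times S^2$, such that $H_2(V_i)$ maps onto $P_i$ and such that replacing every $V_i$ by a ball yields $\ti X$.
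\end{lemma}

\begin{proof}
The mapping cylinder of \eqref{eqn:MN} is a topological $s$--cobordism between the smooth manifolds $M$ and $X\#k(S^2\times S^2)$. The only obstruction to smoothing it relative to the boundary lies in a group isomorphic to $H^3(M;\z/2)=0$, see \cite{KS}.

By Quinn's theorem \cite{Quinn}, a smooth $5$--dimensional $s$--cobordism becomes a product after connected sum with $m(S^2\times S^2)\times[0,1]$ along an arc joining its ends, for some $m$. Let the arc start in $W$, and replace $k$ by $k+m$. The product structure gives a diffeomorphism $M\to X\#k(S^2\times S^2)$ which induces the same maps on $\pi_1$ and $\pi_2$ as the cobordism. Let the $V_i$ be the lifts of the smooth summands.
\end{proof}

Let $X'$ be the connected sum of $\ti X$ with three copies of $\overline{\CP}^2$ along a $G$--orbit, and let $S_1,S_2,S_3\subset X'$ be the exceptional spheres. By a {\em good pair} $(D,D')$ we mean a compact, connected Riemannian $4$--manifold $D'$ with a compact, connected codimension~$0$ submanifold $D$ of its interior, such that $\pi_1(D)\to\pi_1(D')$ is trivial.

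\begin{prop}\label{prop:Z}
Give $X'$ a $G$--invariant metric, and let $\Om\subset X'$ be compact and $G$--invariant. Then a neighbourhood of $\Om\cup S_1\cup S_2\cup S_3$ embeds isometrically and equivariantly in a closed, simply connected Riemannian $G$--manifold $Z$. Moreover, there is a finite $G$--set $J$ and an equivariant family $(U_j,P_j,H_j)_{j\in J}$ with the following properties.
\begin{description}
\item[(Z1)] $U_j$ is a compact, connected codimension~$0$ submanifold of $Z\setminus\Om$ which carries the subgroup $P_j\subset H_2(Z)$. The group $H_2(Z)$ is the orthogonal sum of the $P_j$ and the three groups $\z[S_i]$.
\item[(Z2)] $H_j$ is a vector space of closed $2$--forms supported in the interior of $U_j$. Poincar\'e duality maps it isomorphically onto a maximal positive subspace of $P_j\otimes\R$.
\item[(Z3)] $G$ fixes exactly two elements of $J$. The corresponding $U_j$ are $Q$ and $-Q$, with $P_j=H_2(U_j)$, and they contain the fixed set of $Z$.
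\item[(Z4)] Whenever $U_j$ meets $U_{j'}$, including the case $j=j'$, there is a good pair $(D,D')$ in $Z\setminus\Om$ with $U_j\cup U_{j'}\subset D$. Up to isometry the data $(D',D,U_j,U_{j'},H_j,H_{j'})$ come from a finite list, and each $D'$ meets a bounded number of the others. The list and the bound are independent of $\Om$ and of the metric on $X'$.
\end{description}
\end{prop}

\begin{proof}
Fix a $\Ga$--invariant metric on $\ti M$ and a $G$--invariant metric on $Q$ with a collar attached. Choose spaces of forms as in (Z2) on the $V_i$, on the $W_i$ and on $\pm Q$, equivariantly. Each of these manifolds is simply connected, so adding a collar gives a good pair. Since $\ti M$ is simply connected, we can also choose, equivariantly, a good pair around $V_i\cup W_{i'}$ whenever $V_i$ meets $W_{i'}$. Let $L$ bound the diameters of all these pairs.

Replacing the $V_i$ by balls and blowing up turns $\ti M$ into $X'$. Let $\Om_1\subset\ti M$ be a compact invariant set which is thereby turned into a neighbourhood of $\Om\cup S_1\cup S_2\cup S_3$. Let $I'$ consist of those $i$ for which $V_i$ comes within distance $L$ of $\Om_1$. Let $I''$ consist of $I'$ and those $i$ for which $W_i$ comes within distance $L$ of $\Om_1\cup\bigcup_{i'\in I'}V_{i'}$.

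Apply Lemma~\ref{lemma:Z1} to a compact set which contains $\Om_1$ and, for each $i\in I''$, the $L$--neighbourhood of $V_i\cup W_i$ and homologies between the representatives of $P_i$ in $V_i$ and in $W_i$. To obtain $Z$ from $Z_1$, replace the $V_i$ with $i\in I'$ by balls and blow up the three points.

The $U_j$ are the caps, the $V_i$ with $i\in I''\setminus I'$, and the $W_i$ with $i\notin I''$ which occur in $Z_1$. (The last are listed once for each $i$.) The relevant good pairs avoid $\Om_1$ and the removed summands. We give them their fixed metrics, give a neighbourhood of $\Om\cup S_1\cup S_2\cup S_3$ the metric of $X'$, and extend invariantly over $Z$.
\end{proof}

We end this section with the class that will force a fixed point. Subdivide $K$ barycentrically; from now on ``vertex'' refers to this subdivision. We write $d$ for the CAT(0) distance, so that adjacent vertices have $d<1$. Fix a vertex $o\in\ell$ and let $O$ be its open star.

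\begin{lemma}\label{lemma:xi}
There is a class $\xi\in H^4_G(K,K\setminus O;\z/3)$ in Borel cohomology such that
\[\la f^*\xi,[\ti X/G]\ra\ne0\]
for every $\Ga$--equivariant map $f:\ti X\to K$.
\end{lemma}

Such a map is proper, so $f^*\xi$ is a compactly supported class on $\ti X/G$.

\begin{proof}
Off $\ell$ the action of $G$ is free and $K$ has dimension $2$. Therefore restriction is an isomorphism
\[H^4_G(K,K\setminus O;\z/3)\to H^1(\ell,\ell\setminus O;\z/3)\otimes H^3(BG;\z/3)=\z/3.\]
Let $\xi$ be a generator.

The manifolds $X$ and $M_0$ are topologically bordant over $B\Ga$, and equivariant maps to the contractible space $K$ extend over the covering of a bordism. So we may evaluate $\xi$ on $\partial\ti T/G$ instead. There is a $\Ga$--map $\ti T\to K$ which restricts to the projection $\mathrm{cone}(\Si)\times\ell\to\ell$. Deleting a neighbourhood of the cone line over $\ell$ leaves a homology manifold on which $G$ acts freely, and whose boundary consists of $\partial\ti T$ and $\Si\times\ell$.

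Up to sign, the number in question is therefore the value of a generator of $H^3(BG;\z/3)$ on $[Y]$. It is non-zero, because $H_1(\Si)=H_2(\Si)=0$ implies that $H_3(Y)\to H_3(BG)$ is onto.
\end{proof}

\section{The modified instanton equation}\label{sec:equation}

Let $E\to Z$ be the $\mathrm{SU}(2)$--bundle with $c_2=1$. We regard it as a quaternionic line bundle, so that a trivialization is a unit section. Let $\fg$ be the adjoint bundle, with norm $|\zeta|^2=-\tr\zeta^2$. Connections are of class $L^p_1$ for a fixed even integer $p>4$. The letter $C$ denotes constants which do not depend on $\Om$ or on the connection. In this section they are also independent of the metric on $X'$.

The first lemma is a variant of results in \cite[Section~4.4]{DK}.

\begin{lemma}\label{lemma:gauge}
For any good pair $(D,D')$ there are $\eta_0,C>0$ as follows. If $A$ is an $\mathrm{SU}(2)$--connection over $D'$ with
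\[\|F_A\|_{L^2(D')}+\|F_A^+\|_{L^\infty(D')}\le\eta\le\eta_0,\]
then there is a unit section $\tau$ over $D$ with $|\nabla_A\tau|\le C\eta$.
\end{lemma}

\begin{proof}
Uhlenbeck's gauge fixing theorem \cite{Uh} and the interior estimates for $d^*+d^+$ give such a section on each of a fixed finite collection of small balls. Choose the balls to cover $D'$ minus a thin collar. By subdividing null-homotopies we see that the holonomy around any fixed loop in or near $D$ is within $C\eta$ of the identity.

Now take balls centred in $D$ which cover $D$. Multiply the section $\tau_b$ on each ball $b$ by a constant, so that at the centre it equals the parallel transport of one fixed vector along a fixed path in $D$. Then $|\tau_b-\tau_{b'}|\le C\eta$ on overlaps. Patch the $\tau_b$ by a partition of unity and normalize.
\end{proof}

For $j\in J$ choose a point $q_j\in U_j$. Cover the supports of the forms in $H_j$ by finitely many coordinate balls in $U_j$, choose a subordinate partition of unity, and join $q_j$ to the centres by paths in $U_j$. Given a connection $A$ and $\zeta\in\fg_{q_j}$, transport $\zeta$ along these paths and then radially, and sum using the partition of unity. This gives a continuous section $\sigma_{j,A}(\zeta)$ of $\fg$, of norm at most $|\zeta|$.

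We make these choices on the models in (Z4), and equivariantly. For the two invariant caps this is arranged by taking $q_j\in\Phi$ and averaging over $G$.

Give $H_j$ the norm defined by the intersection form. For
\[v=(v_j)\in\bigoplus_{j\in J}H_j\otimes\fg_{q_j}\]
set $\theta_j:=(1\otimes\sigma_{j,A})v_j$ and $\theta(A,v):=\sum_j\theta_j$. This is a $\fg$--valued $2$--form which vanishes on $\Om$, and $\|\theta\|_{L^2}\le C|v|$. By a {\em solution} we mean a pair $(A,v)$ satisfying
\begin{equation}\label{eqn:main}
\bigl(F_A-\theta(A,v)\bigr)^+=0.
\end{equation}

The equation is invariant under bundle automorphisms covering elements of $G$. Since $\theta$ is a smooth function of $A\in C^0$ and $L^p_1\to C^0$ is compact, it defines a Fredholm problem modulo gauge. The index is
\[8-3(1+b^+(Z))+3\sum_j\dim H_j=5.\]
Define the {\em outer energy} of $(A,v)$ by
\[\eout:=\int_{Z\setminus\Om}|F_A|^2+|v|^2.\]

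\begin{lemma}\label{lemma:energy}
There are $\eps_0,c_0>0$, independent of $\Om$ and of the metric on $X'$, such that every solution with $\eout\le\eps_0$ satisfies
\[\int_\Om|F_A|^2+c_0\,\eout\le8\pi^2.\]
\end{lemma}

\begin{proof}
Because $F_A-\theta$ is anti-self-dual and $\int\la F_A\wedge F_A\ra=-8\pi^2$,
\begin{equation}\label{eqn:identity}
8\pi^2=\|F_A-\theta\|_{L^2}^2+\int\la\theta\wedge\theta\ra-2\int\la F_A\wedge\theta\ra.
\end{equation}
For $j,j'$ and $(D,D')$ as in (Z4) set
\[\eta^2:=\int_{D'}|F_A|^2+\sum_{U_l\cap D'\ne\emptyset}|v_l|^2.\]
The sum of these numbers over all such $j,j'$ is at most $C\eout$. By \eqref{eqn:main} we have $|F_A^+|\le C\eta$ on $D'$. So for small $\eps_0$, Lemma~\ref{lemma:gauge} gives a trivialization over $D$ in which $A=d+\alpha$ with $|\alpha|\le C\eta$.

In this trivialization $v_j$ is a closed $\mathfrak{su}(2)$--valued form supported in $D$, and $|\theta_j-v_j|\le C\eta|v_j|$. The same holds for $j'$. Now $\int\la d\alpha\wedge v_j\ra=0$, and $P_j\perp P_{j'}$ if $j\ne j'$. Therefore
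\[\Bigl|\int\la F_A\wedge\theta_j\ra\Bigr|\le C\eta^3,\qquad
\Bigl|\int\la\theta_j\wedge\theta_{j'}\ra-\delta_{jj'}|v_j|^2\Bigr|\le C\eta^3.\]
Summing and inserting in \eqref{eqn:identity} gives
\[8\pi^2\ge\int_\Om|F_A|^2+\int_{Z\setminus\Om}|F_A-\theta|^2+|v|^2-C\eout^{3/2}.\]
The two middle terms add up to at least $C^{-1}\eout$, and the lemma follows.
\end{proof}

We fix $\eps_0$ so small that the following also holds. For a solution with $\eout\le\eps_0$, any parallel subbundle of $E$ or $\fg\otimes\mathbb C$ over some $U_j$, or over a fixed surface of $G$, is trivial. This is possible because such a subbundle is nearly constant in the trivialization used above.

\section{Abelian solutions}\label{sec:abelian}

Since $Z$ is simply connected and $c_2(E)\neq0$, the stabilizer of a pair $(A,v)$ in the gauge group is $\{\pm1\}$ or $\mathrm U(1)$. In the second case we call the pair {\em Abelian}.

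\begin{prop}\label{prop:abelian}
There is a $G$--invariant metric on $X'$, equal to a $\Ga$--invariant metric on $\ti X$ outside a compact set, with the following property. For any $\Om$ containing the three summands $\overline{\CP}^2$ there are, up to gauge equivalence, exactly three Abelian solutions with $\eout\le\eps_0$. The $i$'th one preserves a splitting $E=L\oplus L^{-1}$ with $c_1(L)$ dual to $S_i$. It has $\eout<\eps_0$, and it has energy at least $8\pi^2-1$ in the $i$'th summand.
\end{prop}

\begin{proof}
An Abelian solution preserves a splitting with $c_1(L)^2=-1$. If $\eout\le\eps_0$ then $L$ is trivial over each $U_j$, so by (Z1) the class $c_1(L)$ is dual to some $\pm S_i$.

For a given splitting, $F_A$ and $v$ take values in a trivial line subbundle of $\fg$, and $\theta=\sum v_j$ is closed. The equation is then affine, with linear part
\begin{equation}\label{eqn:linear}
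(\Om^1(Z)/d\Om^0(Z))\oplus\bigoplus_jH_j\to\Om^+(Z),\qquad(\alpha,v)\mapsto d^+\alpha-\sum_jv_j^+.
\end{equation}
This is an isomorphism, because $b_1(Z)=0$ and the $H_j$ span a maximal positive subspace of $H^2(Z;\R)$. So there is exactly one Abelian solution for each $i$.

Give each summand the Fubini--Study metric outside a very small ball, in which the connected sum is formed. Cutting off the standard reducible instanton near this ball gives a connection in $L\oplus L^{-1}$ whose curvature $F_0$ is supported in the summand and has $\|F_0^+\|_{L^2}$ as small as we like.

The form $\psi:=F_A-F_0-\theta$ is closed and cohomologous to $-\theta$, and $\psi^+=-F_0^+$. Hence $\int\la\psi\wedge\psi\ra=|v|^2$, that is,
\[\|\psi^-\|_{L^2}^2+|v|^2=\|F_0^+\|_{L^2}^2.\]
It follows that $|v|^2$ plus the energy of $A$ outside the summand is at most $C\|F_0^+\|^2_{L^2}$, with $C$ independent of the metric on $X'$. We make this smaller than $\min(\eps_0,1)$. The total energy is at least $8\pi^2$, so the proposition follows.
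\end{proof}

We fix this metric on $X'$. Constants may depend on it from now on. Note that $G$ permutes the three Abelian solutions freely.

\section{Quantization of energy}\label{sec:quant}

Choose a $\Ga$--map $\ti X\to K$ and an equivariant smooth partition of unity $\{\rho_u\}$ on $\ti X$, indexed by the vertices $u$ of $K$ and subordinate to the preimages of their open stars. Pull it back to $X'$ by the blow-down map. The supports have uniformly bounded diameter and the gradients are uniformly bounded. If two supports meet then the vertices are adjacent. Since $K$ is $2$--dimensional,
\begin{equation}\label{eqn:three}
\text{no point of $X'$ lies in more than three of the supports.}
\end{equation}
Set
\[\Om(u,r):=\bigcup_{d(u,w)\le r}\supp\rho_w.\]
From now on $\Om=\Om(o,R)$, where $R$ is large. Constants are independent of $R$.

Since $X'$ is simply connected and is periodic outside a compact set, there are good pairs $(D_u,D_u')$ in $X'$, of finitely many isometry types, and a number $r_0$ with the following two properties. First, if $\supp\rho_u$ meets $\supp\rho_{u'}$, then $D_u\cap D_{u'}$ contains a metric ball of bounded radius which contains both supports. Second, $D_u'$ meets $\supp\rho_w$ only if $d(u,w)\le r_0$.

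Let $A$ be anti-self-dual over $\Om$. We may assume it is smooth in the interior. Set
\[e_u:=\int\rho_u|F_A|^2,\qquad\eta_u^2:=\sum_{d(u,w)\le r_0}e_w,\]
for $d(o,u)\le R$ and $d(o,u)\le R-r_0$, respectively. Given $\delta>0$, we call $u$ {\em cold} if $d(o,u)\le R-r_0$ and $e_w\le2\delta$ whenever $d(u,w)\le r_0$.

For a finite set $\cs$ of vertices, let $\partial\cs$ be the set of $u\in\cs$ adjacent to a vertex outside $\cs$. Fix a smooth non-decreasing function $\beta$ which is $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$, and set
\[h_\cs:=\sum_{u\in\cs}\rho_u,\qquad\beta_\cs:=\beta\circ h_\cs.\]

\begin{lemma}\label{lemma:integer}
Let $\delta$ be sufficiently small. Suppose $\cs$ lies within distance $R$ of $o$ and every vertex in $\partial\cs$ is cold. Then there is an integer $n(\cs)$ such that
\[\Bigl|\,8\pi^2n(\cs)-\int\beta_\cs|F_A|^2\Bigr|\le C\sum_{u\in\partial\cs}\eta_u^2.\]
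If every vertex in $\cs$ is cold then $n(\cs)=0$.
\end{lemma}

\begin{proof}
For every cold $u$ we have $\eta_u^2\le C\delta$, so Lemma~\ref{lemma:gauge} gives a unit section $\tau_u$ over $D_u$ with $|\nabla_A\tau_u|\le C\eta_u$. For cold $u,u'$ whose supports meet, we can then choose constants $g_{u'u}\in\mathrm{Sp}(1)$ such that
\[|\tau_u-\tau_{u'}g_{u'u}|\le C(\eta_u+\eta_{u'})\]
on both supports, with $g_{uu}=1$ and $g_{uu'}=g_{u'u}^{-1}$. These choices are made independently of $\cs$.

Consider the band $\{1/4<h_\cs<3/4\}$. At each of its points some $\rho_w$ with $w\notin\cs$ is positive. So the band is covered by the sets $\{\rho_u>0\}$ with $u\in\partial\cs$, and by \eqref{eqn:three} {\em this covering has no triple overlaps}. On the part of the band where $\rho_u>0$, let $\tau'_u$ be the normalization of
\[\sum_{u'\in\partial\cs}\rho_{u'}\,\tau_{u'}g_{u'u}.\]
Where $\rho_u$ and $\rho_{u'}$ are both positive the sum has only two terms, and so $\tau'_u=\tau'_{u'}g_{u'u}$. Hence there is a flat connection $A_0$ over the band for which all the $\tau'_u$ are parallel. The difference $\alpha:=A-A_0$ satisfies
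\begin{equation}\label{eqn:alpha}
|\alpha(y)|\le C\max\{\eta_u\mid u\in\partial\cs,\ \rho_u(y)>0\}.
\end{equation}
There is no cocycle condition on the constants $g_{u'u}$, so they can be deformed to $1$. Therefore the Chern--Simons invariant of $A_0$ on any closed, oriented hypersurface in the band is zero in $\R/\z$.

On the band, the form $\Theta:=\tr(\alpha\wedge F_A-\frac13\alpha\wedge\alpha\wedge\alpha)$ satisfies $d\Theta=\tr(F_A\wedge F_A)$. Define
\begin{equation}\label{eqn:n}
8\pi^2n(\cs):=\int\bigl(\beta_\cs\tr(F_A\wedge F_A)+d\beta_\cs\wedge\Theta\bigr).
\end{equation}
By Stokes' theorem, for a regular value $t\in(1/3,2/3)$ of $h_\cs$ the right hand side equals
\[\int_{\{h_\cs\ge t\}}\tr(F_A\wedge F_A)-\int_{\partial\{h_\cs\ge t\}}\Theta.\]
Thus $n(\cs)$ is congruent modulo $\z$ to a Chern--Simons invariant of $A_0$, and so it is an integer. The estimate in the lemma follows from \eqref{eqn:alpha} and \eqref{eqn:n}, since $\tr(F_A\wedge F_A)$ is the energy density.

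Finally, suppose all vertices in $\cs$ are cold, and remove them one at a time. Removing $u$ changes the integrand in \eqref{eqn:n} only on $\supp\rho_u$. There the old and the new integrand both have $L^1$--norm at most $C\delta$. For small $\delta$ the integer cannot change, so $n(\cs)=n(\emptyset)=0$.
\end{proof}

Fix $\delta<1$ as in the lemma, and so small that two further conditions hold.
\begin{itemize}
\item Each solution in Proposition~\ref{prop:abelian} has $e_u>\delta$ for some vertex $u$ at bounded distance from $o$.
\item An instanton with energy less than $\delta$ on a fixed neighbourhood of $S_1$ has a trivialization over $S_1$ in which parallel transport along minimal geodesics of $S_1$ is within $1/100$ of the identity.
\end{itemize}

\begin{prop}\label{prop:cluster}
There is an $r$ such that the following holds for all large $R$. Let $(A,v)$ be a solution with $\eout\le\eps_0$, and suppose $e_u\ge\delta$ for some $u$ with $d(o,u)\le R/2$. Then
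\begin{description}
\item[(i)] $\displaystyle\int_{Z\setminus\Om(u,r)}|F_A|^2+|v|^2<\min(\eps_0,\delta)$,
\item[(ii)] $e_w>2\delta$ for some $w$ with $d(u,w)\le r$.
\end{description}
\end{prop}

\begin{proof}
Let $m$ be a large integer, set $r:=m+1+r_0$, and assume $R>2r$. For $t=2,\dots,m+1$ let $\cs_t$ be the set of vertices within distance $t$ of $u$. The sets $\partial\cs_t$ are disjoint, and $\int_\Om|F_A|^2\le8\pi^2$ by Lemma~\ref{lemma:energy}. So for one of these sets $\cs$ we have
\[\sum_{w\in\partial\cs}\eta_w^2\le C/m.\]
For large $m$ the vertices in $\partial\cs$ are cold, and $\int\beta_\cs|F_A|^2$ is within $C/m$ of $8\pi^2n(\cs)$. Since $\beta_\cs=1$ on $\supp\rho_u$, this integral is at least $\delta$. Hence $n(\cs)\ge1$ when $m$ is large.

Lemma~\ref{lemma:energy} now gives
\[\int_\Om(1-\beta_\cs)|F_A|^2+c_0\,\eout\le C/m,\]
which proves (i) for large $m$. Because $n(\cs)\ne0$, some vertex in $\cs$ is not cold. This proves (ii).
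\end{proof}

\section{Invariant solutions}\label{sec:invariant}

The group $G$ acts on the space of gauge equivalence classes of pairs. Suppose it fixes the class of a solution $(A,v)$ with $\eout\le\eps_0$. By Proposition~\ref{prop:abelian} this solution is not Abelian. The automorphisms of $E$ which cover elements of $G$ and preserve $(A,v)$ therefore form an extension of $G$ by $\{\pm1\}$. This extension splits uniquely, making $E$ a $G$--bundle.

Near $[A,v]$ the fixed set of $G$ is a Banach submanifold. Along it, \eqref{eqn:main} restricts to a Fredholm problem with values in the invariant self-dual forms.

\begin{prop}\label{prop:index}
The restricted problem has index $-3$.
\end{prop}

\begin{proof}
The index is $\frac13\sum_{g\in G}\iota(g)$, where $\iota$ is the character of the virtual representation
\[\mathrm{ind}(d_A^*+d_A^+)+\bigoplus_jH_j\otimes\fg_{q_j}.\]
We know that $\iota(1)=5$.

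Let $g\ne1$. Over the fixed surface in $\pm Q$, the element $g$ acts on $\fg$ by a parallel automorphism of order $1$ or $3$. Its trace $t_\pm$ is accordingly $3$ or $0$. Its eigenbundles are trivial by the choice of $\eps_0$. So in the Atiyah--Singer fixed point formula \cite{AS}, a fixed surface $\Phi$ contributes $t_\pm$ times its contribution for the untwisted operator $d^*+d^+$. The latter is minus the average of its contributions to the Lefschetz number and to the $g$--signature, namely
\[-\tfrac12\bigl(\chi(\Phi)+\csc^2(\pi/3)\,\Phi\cdot\Phi\bigr)=-\tfrac12\bigl(-2\pm\tfrac43\bigr).\]

In the finite-dimensional summand only the two invariant caps contribute to the trace. By Lemma~\ref{lemma:Q} they give $t_+$ and $-4t_-$. Altogether
\[\iota(g)=\bigl(\tfrac13+1\bigr)t_++\bigl(\tfrac53-4\bigr)t_-=\tfrac43t_+-\tfrac73t_-.\]
The four possibilities for $\frac13(5+2\iota(g))$ are
\[\begin{array}{c|cccc}
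(t_+,t_-)&(0,0)&(3,0)&(3,3)&(0,3)\\\hline
\text{index}&5/3&13/3&-1/3&-3
\end{array}\]
An index is an integer, so only the last case can occur.
\end{proof}

This is where the choice of knot matters. For the unknot the same calculation gives index $1$.

\section{Proof of theorem}\label{sec:proof}

We will construct a $5$--manifold with a free $G$--action, part of whose boundary maps to $X'$ with a well-defined degree. We then show that this degree is both $\pm1$ and divisible by $3$. Let $K(t)$ denote the open ball of radius $t$ about $o$ in $K$. The number $R$ is fixed and large.

\subsection{The moduli space}

Let $\cu$ be the open set of classes $[A,v]$ such that $\eout<\eps_0$ and $e_u>\delta$ for some $u$ with $d(o,u)\le R/2$. Give each vertex with $d(o,u)\le R/2$ the weight $\max(e_u-\delta,0)$. Taking the barycentre in the CAT(0) space $K$ defines a continuous $G$--map
\[c:\cu\to K.\]
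For a solution in $\cu$, Proposition~\ref{prop:cluster}(i) shows that the vertices of positive weight are within $r+1$ of each other, and hence within $r+1$ of $c[A,v]$.

Similarly, for $y\in X'$ let $f(y)$ be the barycentre of all the vertices with weights $\max(8\pi^2\rho_u(y)-\delta,0)$. Then $f$ is the composite of the blow-down map and a $\Ga$--map $\ti X\to K$.

Let $\cm$ be the set of solutions in $\cu$ for which $c$ lies in the closure of $K(R/4)$. It contains the three Abelian solutions.

\begin{lemma}\label{lemma:compact}
Every sequence in $\cm$ has a subsequence which either converges in $\cm$, or satisfies $v\to0$ and $|F_A|^2\to8\pi^2\delta_y$ for some $y$ in the interior of $\Om$. In the second case $c\to f(y)$.
\end{lemma}

\begin{proof}
The energy, $v$ and $\|F_A^+\|_{L^\infty}$ are bounded, so Uhlenbeck's compactness theorem applies \cite[Section~4.4]{DK}. By Proposition~\ref{prop:cluster}(i), a bubble can only form in the interior of $\Om$. It carries energy at least $8\pi^2$. Lemma~\ref{lemma:energy} then forces all the remaining energy, and $v$, to tend to zero. This is the second case.

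If there is no bubble, a subsequence converges modulo gauge weakly in $L^p_1$, hence in $C^0$. Then $\theta$ converges in $C^0$, and by ellipticity the convergence is strong. The limit is a solution with $\eout\le\eps_0$. By Proposition~\ref{prop:cluster}(ii) it has $e_w\ge2\delta$ for some $w$ with $d(o,w)\le R/4+2r+1\le R/2$. Part (i), applied to the limit, gives $\eout<\eps_0$. So the limit lies in $\cm$.
\end{proof}

Embed $Z$ equivariantly in a Euclidean representation of $G$. Let $s(A)>0$ be the variance of the probability measure proportional to $|F_A|^2$. When $s(A)$ is small, let $z(A)$ be the point of $Z$ nearest to the mean of this measure.

By Lemma~\ref{lemma:compact} the set $\cm\cap\{s\ge s_0\}$ is compact for every $s_0>0$. We choose $s_0$ small, and in particular smaller than the value of $s$ at the Abelian solutions. For points of $\cm$ with $s=s_0$ we then have $z(A)\in\Om$ and $d(c[A,v],f(z(A)))<1$. Moreover, since $Z$ is simply connected, such a connection is as close as we like to the trivial one, in $C^0$ and in a suitable gauge, outside a prescribed small ball about $z(A)$.

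We now make a small $G$--equivariant perturbation of the equation near this compact set, in three steps.
\begin{enumerate}
\item At an Abelian solution, the linearization is the sum of the isomorphism \eqref{eqn:linear} and a complex linear operator of complex index $3$. A finite rank perturbation, as in \cite{D1}, makes it surjective. A neighbourhood of the solution in the zero set is then a cone on $\CP^2$.
\item Along the fixed set of $G$ the index is negative, by Proposition~\ref{prop:index}. A generic invariant perturbation therefore has no zeros there.
\item On the rest of the zero set $G$ acts freely. A further generic invariant perturbation makes the zero set regular and transverse to $\{s=s_0\}$.
\end{enumerate}

Fredholm maps are locally proper. So for small perturbations the zeros near $\cm\cap\{s\ge s_0\}$ which satisfy $s\ge s_0$ and $d(o,c)\le R/4$ still form a compact set. They are as close as we like to $\cm$ in $L^p_1$, so the open conditions noted above persist.

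Delete the three open cones, and keep the part where $c\in K(R/4)$. We obtain a $5$--manifold $\cm'$ with a free $G$--action and a proper $G$--map $c:\cm'\to K(R/4)$. Its boundary is
\[\partial\cm'=\ce\sqcup L_1\sqcup L_2\sqcup L_3,\]
where $\ce$ is the level set $s=s_0$ and $L_i\approx\CP^2$ is the link of the $i$'th Abelian solution.

The determinant line of $d_A^*+d_A^+$ is trivial \cite[Section~5.4]{DK}, and the gauge group preserves the orientation of the space of variables $v$. So the determinant line of our problem is trivial over the connected space of non-Abelian classes. A trivialization orients $\cm'$. The group $G$ preserves this orientation because it has odd order.

Choose a connected, relatively compact, $G$--invariant open set $O'\subset X'$, independent of $R$, which contains $S_1$ and $f^{-1}(K(3))$. Since $R$ is large, $z:\ce\to X'$ is proper over $O'$. Let $\deg z$ be its degree there.

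\subsection{The degree}

\begin{lemma}\label{lemma:degree}
$\deg z=\pm1$.
\end{lemma}

\begin{proof}
We use Donaldson's class
\[\mu:=-\tfrac14p_1(\mathbb E)/[S_1]\in H^2(\cm';\mathbb Q),\]
where $\mathbb E\to\cm'\times Z$ is the universal $\mathrm{SO}(3)$--bundle.

We will twice use the following observation. A trivialization in which a connection is close to the product connection identifies all fibres with the fibre at a base point. Any two such identifications are close to each other, so in a family of connections they can be patched by a partition of unity on the parameter space. Where this applies, $\mathbb E$ is pulled back from the parameter space.

First suppose $c[A,v]\notin K(R/8)$. Before perturbation the energy near $S_1$ is less than $\delta$, by Proposition~\ref{prop:cluster}(i). By the choice of $\delta$ the observation applies over $S_1$. Hence $\mu$ vanishes outside a compact subset of $\cm'$, and it lifts to a compactly supported class $\mu_c$.

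Next, the observation applies on the complement in $\ce\times Z$ of a tubular neighbourhood of the graph of $z$, with a base point in $Z\setminus\Om$. There $\mathbb E$ is isomorphic to the pull-back of a bundle $\mathbb E_0\to\ce$. By the Thom isomorphism, $p_1(\mathbb E)-p_1(\mathbb E_0)$ is a multiple of the class dual to the graph, over each component of $\ce$. Restricting to a fibre $Z$ shows that the multiple is $-4$. Thus $\mu|_\ce=z^*\sigma$, where $\sigma\in H_c^2(O')$ is dual to $S_1$. As $z^*\sigma$ also has compact support,
\[\la\mu_c\cup\mu,[\ce]\ra=\la\mu\cup z^*\sigma,[\ce]\ra=\la z^*\sigma^2,[\ce]\ra=-\deg z.\]

Finally, the restriction of $\mu$ to $L_i$ is $\pm(S_i\cdot S_1)$ times the generator of $H^2(\CP^2)$, see \cite[Section~5.1]{DK}. So $\mu^2$ evaluates to $\pm1$ on $L_1$ and to $0$ on $L_2$ and $L_3$. The lemma follows because $\mu_c\cup\mu$ evaluates to zero on $\partial\cm'$.
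\end{proof}

\subsection{Conclusion}

Since $G$ acts freely on $\cm'$ and $c$ is proper, the class $\xi$ of Lemma~\ref{lemma:xi} pulls back to
\[c^*\xi\in H^4_c(\cm'/G;\z/3).\]
This class evaluates to zero on the boundary, which is $(\ce/G)\sqcup\CP^2$.

The Borel construction of $K$ is a model for $BG$, and $\CP^2$ is simply connected. So the map from $\CP^2$ to this space is null-homotopic, and $\CP^2$ contributes nothing.

On $\ce$, the maps $c$ and $f\circ z$ are joined by the geodesic homotopy. This homotopy is equivariant and moves points by less than $1$, so the set of points whose tracks meet $O$ is relatively compact in $z^{-1}(O')$. Therefore
\[0=\la c^*\xi,[\ce/G]\ra=\deg z\cdot\la f^*\xi,[X'/G]\ra\quad\text{in }\z/3.\]

The first factor on the right is $\pm1$ by Lemma~\ref{lemma:degree}. The second is non-zero by Lemma~\ref{lemma:xi}, since the blow-down map has degree one. This contradiction shows that $X$ does not exist, for any value of $n$ in Section~\ref{sec:examples}. Theorem~\ref{thm:main} is proved.\qed

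\begin{thebibliography}{99}

\bibitem{AS} M.~F. Atiyah and I.~M. Singer. The index of elliptic operators: III. {\em Ann. of Math.}, 87:546--604, 1968.

\bibitem{Bohr} C.~Bohr. On the signatures of even $4$--manifolds. {\em Math. Proc. Cambridge Philos. Soc.}, 132, 2002. arXiv:math/0002151.

\bibitem{BM} P.~J. Braam and G.~Mati\'c. The Smith conjecture in dimension four and equivariant gauge theory. {\em Forum Math.}, 5:299--311, 1993.

\bibitem{BH} M.~R. Bridson and A.~Haefliger. {\em Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{D1} S.~K. Donaldson. An application of gauge theory to four dimensional topology. {\em J.~Diff. Geom.}, 18:279--315, 1983.

\bibitem{D2} S.~K. Donaldson. Connections, cohomology and the intersection forms of $4$--manifolds. {\em J.~Diff. Geom.}, 24:275--341, 1986.

\bibitem{DK} S.~K. Donaldson and P.~B. Kronheimer. {\em The Geometry of Four-Manifolds}. Oxford University Press, 1990.

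\bibitem{FS} R.~Fintushel and R.~J. Stern. Pseudofree orbifolds. {\em Ann. of Math.}, 122:335--364, 1985.

\bibitem{FQ} M.~Freedman and F.~Quinn. {\em Topology of $4$--manifolds}. Princeton University Press, 1990.

\bibitem{FHMT} S.~Friedl, I.~Hambleton, P.~Melvin, and P.~Teichner. Non-smoothable four-manifolds with infinite cyclic fundamental group. {\em Int. Math. Res. Not.}, (11), 2007.

\bibitem{Fr} K.~A. Fr{\o}yshov. $4$--manifolds and intersection forms with local coefficients. {\em J.~Diff. Geom.}, 91:233--259, 2012.

\bibitem{Fu1} M.~Furuta. A remark on a fixed point of finite group action on $S^4$. {\em Topology}, 28:35--38, 1989.

\bibitem{Fu2} M.~Furuta. Monopole equation and the $\frac{11}8$--conjecture. {\em Math. Res. Lett.}, 8:279--291, 2001.

\bibitem{HL} I.~Hambleton and R.~Lee. Perturbation of equivariant moduli spaces. {\em Math. Ann.}, 293:17--37, 1992.

\bibitem{Kato} T.~Kato. Covering monopole map and higher degree in non commutative geometry. arXiv:1606.02402.

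\bibitem{KS} R.~C. Kirby and L.~C. Siebenmann. {\em Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}. Princeton University Press, 1977.

\bibitem{KL} S.~Kwasik and T.~Lawson. Nonsmoothable $Z_p$ actions on contractible $4$--manifolds. {\em J. Reine Angew. Math.}, 437:29--54, 1993.

\bibitem{Leary} I.~J. Leary. A metric Kan--Thurston theorem. {\em J. Topology}, 6:251--284, 2013.

\bibitem{Nak} N.~Nakamura. $\mathrm{Pin}^-(2)$--monopole equations and intersection forms with local coefficients of $4$--manifolds. {\em Math. Ann.}, 357:915--939, 2013.

\bibitem{PRT} M.~Powell, A.~Ray, and P.~Teichner. The $4$--dimensional disc embedding theorem and dual spheres. arXiv:2006.05209.

\bibitem{Quinn} F.~Quinn. The stable topology of $4$--manifolds. {\em Topology Appl.}, 15:71--77, 1983.

\bibitem{T1} C.~H. Taubes. Self-dual connections on $4$--manifolds with indefinite intersection matrix. {\em J.~Diff. Geom.}, 19:517--560, 1984.

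\bibitem{T2} C.~H. Taubes. Gauge theory on asymptotically periodic $4$--manifolds. {\em J.~Diff. Geom.}, 25:363--430, 1987.

\bibitem{Uh} K.~K. Uhlenbeck. Connections with $L^p$ bounds on curvature. {\em Comm. Math. Phys.}, 83:31--42, 1982.

\bibitem{W} S.~Weinberger. On fibering four- and five-manifolds. {\em Israel J. Math.}, 59:1--7, 1987.

\end{thebibliography}

\end{document}
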